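\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\pr}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\iM}{\mathring{M}}
\newcommand{\pM}{\partial M}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\lc}{\,\llcorner\,}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\graph}{graph}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
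\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Min-max theory for capillary hypersurfaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a nontrivial, almost properly embedded capillary hypersurface in every compact Riemannian manifold with boundary of dimension $n+1\ge3$. The metric, the prescribed mean curvature and the prescribed contact angle are arbitrary smooth data. The hypersurface is smooth if $n+1\le5$, and in general its singular set has dimension at most $n-5$. The bound improves to $n-7$ for contact angles near $0$, $\frac\pi2$ or $\pi$. For this we also show that stable capillary cones with small angle are flat up to dimension six.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

A liquid at rest in a container $(M^{n+1},g)$ fills a region $\Om$ that is critical for Gauss' free energy
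\begin{equation}\label{eq:A}
\A(\Om)=\mH^n(\pr\Om\cap\iM)+\int_{\pr\Om\cap\pM}\cos\theta\,d\mH^n-\int_\Om h .
\end{equation}
The function $\theta$ describes adhesion to the wall $\pM$, and $h$ is a potential. A smooth critical interface $\Si$ is a \emph{capillary hypersurface}:
\begin{equation}\label{eq:EL}
H=h\quad\text{on }\Si,\qquad \ip{\nu,N}=\cos\theta\quad\text{on }\pr\Si\subset\pM .
\end{equation}
Here $\nu$ and $N$ are the outer unit normals of $\Om$ and $M$, and $H=\Div_\Si\nu$. The energy is often minimized by the empty or the full container, so one looks for saddle points. Li, Zhou and Zhu \cite{LZZ} found such a solution when $n=2$, the functions $h$ and $\theta$ are constant, and the metric is generic.

In this paper we remove all three restrictions. For a constant angle $\theta$, let $n_*(\theta)$ be the largest integer at most $7$ such that all stable capillary cones of angle $\theta$ and smaller dimension are flat (Definition \ref{def:cone}).

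\begin{theorem}\label{thm:main}
Let $(M^{n+1},g)$, $n\ge2$, be a compact connected Riemannian manifold with smooth boundary. Let $h:M\to\R$ and $\theta:\pM\to(0,\pi)$ be smooth. Then there are a closed set $S\subset M$ and a nonempty, smooth, almost properly embedded hypersurface $\Si$ of $M\setminus S$, of finite area, which satisfies \eqref{eq:EL}, with
\[
\dim_\mH(S\cap\iM)\le n-7,\qquad \dim_\mH(S\cap\pM)\le n-n_*,\qquad n_*:=\min_{x\in\pM}n_*(\theta(x))\ge5 .
\]
A set of negative dimension is empty. In particular, $\Si$ is smooth and compact whenever $3\le n+1\le5$. If $h$ has no zeros, then $\Si$ has multiplicity one.
\end{theorem}

As in \cite{LZZ}, $\Si$ may touch itself or the wall tangentially, and $\pr\Si$ may be empty. It can lie entirely in the wall only if some component of $\pM$ has mean curvature $h$ for one of its two normals.

The inequality $n_*(\theta)\ge5$ is due to Wang and Zhang \cite{WZ}, who also showed that $n_*(\theta)=7$ near $\theta=\frac\pi2$. We obtain the same value at the two ends of the range.

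\begin{theorem}\label{thm:cones}
There is $\theta_0>0$ such that $n_*(\theta)=7$ whenever $\min\{\theta,\pi-\theta\}<\theta_0$.
\end{theorem}

So for angles near $0$, $\frac\pi2$ or $\pi$, the hypersurface of Theorem \ref{thm:main} is smooth up to $n+1=7$, and $\dim_\mH S\le n-7$ in general. Seven is the natural threshold, since there are minimizing capillary cones with boundary singularities of codimension seven \cite{FTW}. One expects $n_*(\theta)=7$ for every $\theta$. We do not prove this: cones of dimensions five and six remain unclassified at intermediate angles. Any such classification would improve Theorem \ref{thm:main} with no change in its proof.

Theorem \ref{thm:cones} is deduced from the recent classification of stable solutions of the one-phase Bernoulli problem \cite{OAI,FR,LoZ}. These preprints rest on a large exact computation, and they are not used elsewhere in the paper. The passage from small angles to the one-phase problem was made for minimizers by Chodosh--Edelen--Li \cite{CEL}, and for stable solutions in dimension three by Chan--Fern\'andez-Real--Figalli--Serra \cite{CFFS}.

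The min-max method goes back to Almgren and Pitts \cite{Pitts}, with regularity in all dimensions due to Schoen--Simon \cite{SS}. Closed hypersurfaces of constant or prescribed mean curvature were constructed in \cite{ZZ1,ZZ2,Dey,BW}, and the case $\theta\equiv\frac\pi2$ was treated in \cite{LiZ,SWZ}. For other angles the almost embedded theory has been three-dimensional. Besides \cite{LZZ}, De Masi and De Philippis \cite{DD} constructed minimal capillary surfaces in convex domains of $\R^3$. Wang and Zhang \cite{WZ} recently proved a compactness theorem for stable \emph{minimal} capillary hypersurfaces in a Euclidean half-space. They remark that it supplies the regularity needed to extend \cite{LZZ,DD} to five-dimensional manifolds. A compactness theory with both wetting and potential energy is asked for in \cite[Question 1.21]{BLPS}; Theorem \ref{thm:compact} gives one for boundaries.

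\subsection{Overview of the proof}
The Almgren--Pitts scheme produces sets that are almost minimizing in suitable regions. One usually replaces them by local minimizers and then glues the replacements to each other by unique continuation. The genericity assumption of \cite{LZZ} is used in this gluing.

We avoid that step. In Pitts' constrained minimization problem we add to $\A$ a small multiple of the squared distance from the original set. This distance compares the two area measures in a weak Hilbert norm. The penalized minimizers then have the same limit as the original sets. The main point is that they are also almost-minimizers in the sense of De Philippis--Maggi \cite{DM1}. Moreover they solve \eqref{eq:EL} exactly for slightly perturbed data, and they are stable up to a lower order term. Penalization is used in a similar spirit in the selection principle of Cicalese--Leonardi \cite{CL}.

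Regularity of the min-max limit is thereby reduced to a compactness theorem. We prove it along the lines of \cite{SS}, using the De Giorgi iteration of Bellettini \cite{Bel} and the capillary tilt function of Wang--Zhang \cite{WZ}. The same estimate handles sheets that collapse onto the wall, and it removes the one point at which stability may fail.

\subsection*{Outline of the paper}
Section \ref{S:prelim} fixes notation and proves the tilt estimate. Section \ref{S:setup} contains the compactness and removable singularity theorems and states the min-max theorem. Section \ref{S:am} treats the penalized problem, Section \ref{S:exist} produces almost minimizing sets, and Section \ref{S:reg} completes the proof of Theorem \ref{thm:main}. Appendix \ref{S:interp} contains an interpolation lemma, and Appendix \ref{S:cones} proves Theorem \ref{thm:cones}.

\section{Preliminaries}\label{S:prelim}

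\subsubsection*{Basic notation}
We regard $M$ as a domain in a closed manifold, and $B_r(p)$ is the part in $M$ of a metric ball of that manifold. Sets have finite perimeter and are taken modulo null sets. We write $|E|$ for volume, $P(E)$ for perimeter in $\iM$, and $E\sd F$ for symmetric difference. Convergence of sets means $L^1$ convergence. Charts take values in $\R^{n+1}$ or in $\HH=\{x_0\ge0\}$, whose boundary is also called the wall. We put $\sigma=\cos\theta$.

\subsection{The capillary functional}
Choose a smooth vector field $Z$ with $\ip{Z,N}=\sigma$ on $\pM$ and $|Z|\le\sigma_0<1$. As in \cite{DM1}, the divergence theorem gives
\begin{equation}\label{eq:m}
\A(E)=m_E(M)-\int_Ef,\qquad m_E:=(1-\ip{Z,\nu_E})\,\mH^n\lc(\pr^*E\cap\iM),\qquad f:=h-\Div Z .
\end{equation}
We use three standard facts.
\begin{enumerate}
\item[(P1)] The measure $m_E$ is comparable to the perimeter measure. If $E_j\to E$ and $m_{E_j}\wto m$, then $m\ge m_E$. Indeed, in $\iM$ the term containing $Z$ is linear in $D\chi_E$, and $m_E(\pM)=0$. Hence the sublevel sets of $\A$ are compact.
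\item[(P2)] $|\A(E\sd T)-\A(E)|\le C(P(T)+|T|)$, by \eqref{eq:A} and the trace inequality.
\item[(P3)] Let $\psi$ be Lipschitz and $O=\{\psi>t\}$. For almost every $t$, the set $F'=(E\cap O)\cup(F\setminus O)$ satisfies
\[m_{F'}\le m_E\lc O+m_F\lc(M\setminus O)+2\mH^n\lc(\{\psi=t\}\cap(E\sd F)).\]
\end{enumerate}

In a chart, $E\mapsto m_E(a)=\int a\,dm_E$ is a smooth elliptic surface energy for any smooth $a>0$. The next result therefore follows from \cite{DM1,DM2} at the wall and from the classical theory in the interior.

\begin{theorem}[De Philippis--Maggi]\label{thm:DM}
Let $U\subset M$ be relatively open and $\Lambda,r_0>0$. Suppose $m_E(a)\le m_F(a)+\Lambda|E\sd F|$ whenever $E\sd F$ lies in a ball of radius at most $r_0$ contained in $U$. Then, in $U$ and outside a relatively closed set $S$ with $\mH^{n-2}(S)=0$, the closure of $\pr^*E\cap\iM$ is an embedded $C^{1,\alpha}$ hypersurface. It meets $\pM$ exactly along its boundary, where $\ip{\nu,N}=\sigma$.
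\end{theorem}

Let $\Si$ solve \eqref{eq:EL}. Write $A=\nabla\nu$ for its second fundamental form, $\eta=(N-\sigma\nu)/\sin\theta$ for its outer conormal, and $q=-\cot\theta\,A(\eta,\eta)$. For a variation tangent to the wall with normal speed $\phi$, the second variation of $\A$ is
\[\int_\Si|\nabla\phi|^2-(|A|^2+b)\phi^2-\int_{\pr\Si}(q+b')\phi^2 ,\]
where $b,b'$ are bounded in terms of $g,h,\theta$. See \cite{RS}; variable $h$ and $\theta$ only add bounded terms. We call $\Si$ \emph{$K$-stable} if
\begin{equation}\label{eq:stab}
\int_\Si|A|^2\phi^2+\int_{\pr\Si}q\phi^2\le\int_\Si(|\nabla\phi|^2+K^2\phi^2)+K\int_{\pr\Si}\phi^2
\end{equation}
for all compactly supported Lipschitz $\phi$, which need not vanish on $\pr\Si$. Magnification by $1/r$ replaces $K$ by $Kr$.

\subsection{Almost properly embedded hypersurfaces}
A \emph{box} in a chart is the part in $M$ of a set $\{y+te:y\in D,\ t\in I\}$. Here $e$ is a unit vector, $D\subset e^\perp$ is an open ball and $I$ is an open interval. We require one of the following:
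\begin{enumerate}
\item[(I)] the box does not meet the wall;
\item[(II)] $e=\pr_0$ and $I$ is centered at $0$;
\item[(III)] $e$ is tangent to the wall and $D$ is centered on the wall.
\end{enumerate}
The \emph{base} of the box is $D$, or $D\cap\HH$ in type (III).

A \emph{stack} is a finite, possibly empty, family of smooth graphs $u_1\le\dots\le u_l$ over the base. These \emph{sheets} lie in $M$ and take values in the closed middle half of $I$. Their unit normals $\nu_j$ point alternately up and down, and each sheet satisfies \eqref{eq:EL}. In type (II) the sheets have no boundary but may touch the wall.

By the strong maximum principle and the Hopf lemma, two sheets with the same orientation are either disjoint or equal. So the distinct lifts $x\mapsto(x,\nu_j(x))$ to the tangent bundle are disjoint.

\begin{definition}
An \emph{almost properly embedded capillary hypersurface} of a relatively open set $U$ is a two-sided proper immersion $\Si\to U$, with a locally constant multiplicity, such that each point of $U$ lies in a box in which $\Si$, counted with multiplicity, is a stack. We identify $\Si$ with its lift, which is embedded.
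\end{definition}

Let $m$ be a measure and $E$ a set. A stack \emph{represents} $(m,E)$ in its box if
\[m=\sum_j(1-\ip{Z,\nu_j})\,\mH^n\lc\graph u_j\]
there, and $E$ consists of every other region cut out by the sheets, with $\nu_j$ as outer normals. Some of the regions may be empty.

\begin{lemma}\label{lem:patch}
The stacks representing a given pair $(m,E)$ form a single almost properly embedded capillary hypersurface of the union of their boxes.
\end{lemma}

\begin{proof}
It suffices to show that $(m,E)$ determines the lifted area measure of a representing stack. Let $x$ be a point of a sheet that is not a boundary point. The sheets through $x$ share a tangent plane, which is determined by $m$. Let $\nu$ be a unit normal to it, and let $k_\pm$ count the sheets with normal $\pm\nu$. The density of $m$ at $x$ is
\[(k_++k_-)-\ip{Z,\nu}(k_+-k_-).\]
If $x\in\iM$, the blow-up of $E$ at $x$ determines $k_+-k_-$, and hence $k_\pm$. If $x\in\pM$, it determines $k_+-k_-$ up to two consecutive values. These give different densities, because $k_++k_-$ has the parity of $k_+-k_-$ and $|Z|<1$.
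\end{proof}

\subsection{Stable cones}
\begin{definition}\label{def:cone}
A \emph{stable capillary cone} of dimension $k\ge3$ is a cone in a half-space of $\R^{k+1}$ which, away from the vertex, is $0$-stable and solves \eqref{eq:EL} with $h=0$ and constant $\theta$. Its link must be a compact, connected, smoothly immersed hypersurface with boundary whose interior is embedded in the open hemisphere. The cone is \emph{flat} if it is a half-hyperplane.
\end{definition}

\begin{theorem}[Wang--Zhang \cite{WZ}]
Stable capillary cones are flat if $k=3,4$; if $k=5$ and $|\theta-90^\circ|<16.664^\circ$; and if $k=6$ and $|\theta-90^\circ|<4.580^\circ$.
\end{theorem}

\subsection{A tilt estimate}
Work in the unit ball $U$ of $\R^{n+1}$ or $\HH$. Choose a $g$-orthonormal frame $e_0,\dots,e_n$ with $e_0=N$ on the wall, and extend $\sigma=\cos\theta$ to $U$. If there is no wall, take $\sigma=0$. With $\nu_a=\ip{\nu,e_a}$ and a small constant $\kappa=\kappa(n,\sigma_0)\in(0,1]$, set
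\[
G_1=(\nu_1^2+\dots+\nu_n^2)^{1/2},\qquad G_2=\big(\nu_2^2+\dots+\nu_n^2+\kappa(\nu_0-\sigma)^2\big)^{1/2}.
\]
Then $G_1$ vanishes when $\nu=\pm e_0$, and $G_2$ vanishes when $\nu=\sigma e_0\pm\sin\theta\,e_1$. In particular $G_1+G_2$ has a positive lower bound.

The function $G_2$ and the test function $(G_2-t\varphi)_+$ below are taken from \cite{WZ}. The function $\varphi$ appears in \cite{AS,LZZ}.

\begin{proposition}\label{prop:tilt}
Assume that $g\ge K^{-1}\de$, that $g,h,\sigma$ and the frame are bounded by $K$ in $C^3(U)$, and that $|\sigma|\le\sigma_0$. Let $S$ be a point, or a relatively closed set with $\mH^{n-2}(S)=0$. Let $\Si$ be a two-sided $K$-stable solution of \eqref{eq:EL}, properly immersed in $U\setminus S$, with $\mH^n(\Si\cap B_r(x))\le Kr^n$ for all balls. Let $G$ be $G_1$ or $G_2$. Then:
\begin{enumerate}
\item $\int_{\Si\cap B_{3/4}}|A|^2\le C(n,K,\sigma_0)$;
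\item for each $t>0$ there is $\ep(t,n,K,\sigma_0)>0$ such that $\mH^n(\{G>\ep\})\le\ep$ implies $G\le t$ on $\Si\cap B_{1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $L=\Delta+|A|^2$, $\E=1+|A|$ and $\varphi=1-\sigma\nu_0\in[1-\sigma_0,2]$.

\step{1} We claim that, where $G>0$,
\begin{equation}\label{eq:diff}
\begin{aligned}
L\varphi&=|A|^2+O(\E),& G\,LG&\ge c|A|^2-C\E&&\text{on }\Si,\\
\pr_\eta\varphi&=q\varphi+O(1),& \pr_\eta G&=qG+O(1)&&\text{on }\pr\Si,
\end{aligned}
\end{equation}
and that the statements about $\varphi$ hold everywhere.

The Codazzi equations give $\nabla\nu_a=Ae_a^\top+O(1)$ and $L\nu_a=O(\E)$, which yields the first formula. Differentiating $\nu_0=\sigma$ along $\pr\Si$ gives $A\eta=A(\eta,\eta)\eta+O(1)$. Hence
\[\pr_\eta\nu_0=\sin\theta\,A(\eta,\eta)+O(1),\qquad \pr_\eta\nu_a=q\nu_a+O(1)\quad(a\ge1).\]
Since $\nu_0=\sigma$ and $\varphi=\sin^2\theta$ on $\pr\Si$, both boundary formulas follow.

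Write $G=|w|$, where $w=\sum_{a\ge1}\nu_ae_a$ or $w=\sum_{a\ge2}\nu_ae_a+\sqrt\kappa(\nu_0-\sigma)e_0$. Let $B$ be the linear part of the map $\nu\mapsto w$. Then
\[
G\,LG=\ip{w,Lw}+\operatorname{tr}(TA^2)+O(\E),\qquad T(v,v)=|Bv|^2-\ip{Bv,w}^2/G^2\quad(v\perp\nu),
\]
where $L$ acts on the components of $w$. Up to an error $O(\E)$ we may treat $A$ as trace-free.

For $G_1$ we have $Lw=O(\E)$, and $T$ is the projection onto $\{e_0,w\}^\perp$, which has codimension one in $\nu^\perp$. Hence $\operatorname{tr}(TA^2)\ge|A|^2/n$.

For $G_2$ put $\psi=\nu_0-\sigma$ and $\sum_{a\ge2}\nu_ae_a=r\omega$, with $\omega\perp e_0,e_1$ a unit vector. Let $v^\sharp$ be the projection of $v$ onto $\{e_0,e_1,\omega\}^\perp\subset\nu^\perp$. Then
\[
T(v,v)=|v^\sharp|^2+\kappa\ip{v,\ell}^2/G^2,\qquad \ell=\psi\omega-re_0 .
\]
Since $\ip{\ell,\nu}=-r\sigma$, we have $|\ell^\top|^2=\psi^2+r^2\sin^2\theta\ge G^2\sin^2\theta$. So $T\ge\diag(0,\tau,1,\dots,1)$ in a suitable orthonormal basis, with $\tau=\kappa\sin^2\theta$.

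Fix $\beta\in(\frac{\sigma_0}{1+\sigma_0},\frac12)$. In $\operatorname{tr}(TA^2)$ the off-diagonal entries of $A$ have average weight at least $\tau/2$. The trace condition gives
\[A_{11}^2\le(\beta^{-1}-1)A_{22}^2+C(n,\beta)\sum_{j\ge3}A_{jj}^2.\]
Thus $\operatorname{tr}(TA^2)\ge\beta\tau|A|^2$ if $\kappa$ is small. Finally $\ip{w,Lw}=-\kappa\sigma\psi|A|^2+O(\E)$, and
\[\kappa\sigma\psi\le\kappa|\sigma|(1-|\sigma|)\le\tfrac{\sigma_0}{1+\sigma_0}\tau.\]
This proves \eqref{eq:diff}.

\step{2} Let $\phi$ be a cutoff function vanishing near $S$. The divergence theorem for $\xi e_0^\top$ gives the trace inequality
\begin{equation}\label{eq:trace}
\int_{\pr\Si}\xi\le C\int_\Si(|\nabla\xi|+\xi)\qquad(\xi\ge0).
\end{equation}
Let $u=\varphi$ or $u=G-t\varphi$. Insert $u_+\phi$ in \eqref{eq:stab} and integrate by parts. By \eqref{eq:diff} the terms containing $q$ cancel, leaving a boundary term at most $C\int_{\pr\Si}u_+\phi^2$. Using \eqref{eq:trace} and $|\nabla u|\le C\E$ we get
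\[
\int_\Si u_+\phi^2Lu\le C\int_{\{u>0\}}(|\nabla\phi|^2+\E\phi^2).
\]
For $u=\varphi$ this gives $\int|A|^2\phi^2\le C\int(|\nabla\phi|^2+\phi^2)$. For $u=G-t\varphi$ with $t$ small, \eqref{eq:diff} gives $Lu\ge c|A|^2-C_t\E$ on $\{u>0\}$, so
\begin{equation}\label{eq:cacc}
\int_\Si(G-t\varphi)_+|A|^2\phi^2\le C_t\int_{\{G>t\varphi\}}(|\nabla\phi|^2+\E\phi^2).
\end{equation}
The Michael--Simon inequality \cite{MS} in the coordinate metric, with its boundary term estimated by \eqref{eq:trace}, gives
\begin{equation}\label{eq:sob}
\|\xi\|_{L^{n/(n-1)}(\Si)}\le C\int_\Si(|\nabla\xi|+\E\xi).
\end{equation}
By the area bound, $S$ has zero $2$-capacity in $\Si$. So these inequalities extend to cutoffs that do not vanish near $S$. This proves (1).

\step{3} Fix $t$ small and allow constants to depend on it. Put $t_j=t(1-2^{-j-1})$, $r_j=\frac12+2^{-j-2}$, and
\[\Si_j=\{G>t_j\varphi\}\cap B_{r_j},\qquad y_j=\int_{\Si_j}\E.\]
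Let $\phi$ be a cutoff between $B_{r_{j+1}}$ and $B_{r_j}$. Apply \eqref{eq:cacc} at level $t_j$, and apply \eqref{eq:sob} to $\phi\min\{1,(G/\varphi-t_j)_+/(t_{j+1}-t_j)\}$. This gives
\[
\int_{\Si_{j+1}}\E^2\le C^{j+1}y_j,\qquad \mH^n(\Si_{j+1})\le C^{j+1}y_j^{\frac n{n-1}}.
\]
By Cauchy--Schwarz, $y_{j+1}\le C^{j+1}y_j^{1+\frac1{2n-2}}$. So $y_j\to0$ if $y_0$ is small. By (1), $y_0\le C\mH^n(\Si_0)^{1/2}$, which is small if $\ep$ is. Hence $G\le t\varphi\le2t$ on $\Si\cap B_{1/2}$.
\end{proof}

\section{Setups and main results}\label{S:setup}

\subsection{Compactness}
Let $U$ be a relatively open subset of $M$, $\R^{n+1}$ or $\HH$.

\begin{definition}
A sequence of sets $E_i$, with smooth data $(g_i,h_i,\theta_i)$ converging smoothly to $(g,h,\theta)$, is \emph{admissible in $U$} if the following hold on each compact subset of $U$ for large $i$.
\begin{enumerate}
\item The perimeters are uniformly bounded, and $E_i$ is stationary for the energy with data $(g_i,h_i,\theta_i)$ under flows tangent to the wall.
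\item Outside a closed set $S_i$ with $\mH^{n-2}(S_i)=0$, the closure of the interior boundary of $E_i$ is a smooth embedded solution $\Si_i$ of \eqref{eq:EL}, meeting the wall exactly along $\pr\Si_i$.
\item $\Si_i$ is $K$-stable, with $K$ independent of $i$.
\end{enumerate}
\end{definition}

Passing to a subsequence, we always assume that $E_i\to E$, that the lifted area measures of $\Si_i$ converge to a measure $V$ on the tangent bundle, and that
\[
\mu_i:=\mH^n\lc\Si_i+(1+\sigma_i\chi_{E_i})\,\mH^n\lc\pM\ \wto\ \mu .
\]
By (1), the varifold with weight $\mu_i$ has first variation at most $C\int|X|\,d\mu_i$ along vector fields $X$ tangent to the wall. The same is true of the limit. The monotonicity formula for such varifolds \cite{GJ,GLZ} has three standard consequences \cite{Simon,White}.
\begin{itemize}
\item $\mu_i(B_r(x))\le Cr^n$ locally uniformly.
\item Tangent measures of $\mu$ are cones.
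\item The interior points at which no tangent measure is invariant under an $(l+1)$-dimensional subspace form a set of dimension at most $l$. The same holds for points of the wall and subspaces of the wall.
\end{itemize}

We call $x$ a \emph{sheeting point} if it lies in a box in which, for all large $i$, $\overline{\Si_i}$ is a stack with uniformly bounded gradients. Let $S_\infty$ be the relatively closed set of all other points of $U$.

\begin{lemma}\label{lem:graph}
Suppose that, within a box, $\Si_i$ lies in the middle half and satisfies $|\ip{\nu,e}|\ge c>0$. In type {\rm(II)} suppose also that it has no boundary. Then $\overline{\Si_i}$ is a stack in that box, with a gradient bound depending only on $c$ and the metric. Stacks with bounded gradients satisfy uniform $C^l$ bounds on compact subsets of the base, for every $l$.
\end{lemma}

\begin{proof}
Let $T$ be the projection of $S_i$ to the base. It is relatively closed and $\mH^{n-1}$-null, so its complement is connected. Over this complement, the projection of $\Si_i$ is a proper local diffeomorphism, hence a finite covering. Since $\Si_i$ is embedded, ordering the points of each fibre trivializes the covering. Since $\Si_i$ bounds $E_i$, the normals alternate.

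The resulting functions have bounded gradient. The set $T$ is removable both for the Lipschitz bound and for the weak form of \eqref{eq:EL}, which is the Euler--Lagrange equation of \eqref{eq:m} with its natural boundary condition. The $C^{1,\alpha}$ estimates for interior and conormal problems \cite{LU}, followed by Schauder estimates, finish the proof.
\end{proof}

Thus, along a subsequence, $\Si_i$ converges smoothly in $U\setminus S_\infty$ to an almost properly embedded capillary hypersurface $\Si$, whose lifted area measure is $V$ there. It is $K$-stable. To see this, extend a test function on one component of $\Si$ to a function $\Phi$ on the tangent bundle, and insert $\Phi(x,\nu_i)$ in \eqref{eq:stab}.

A \emph{blow-up sequence} is an admissible sequence in $\R^{n+1}$ or $\HH$ whose data converge to the Euclidean metric, $h=0$ and a constant angle, and whose stability constants tend to zero. Its limit $V$ is \emph{flat} if it is carried by one of the following models, where $V=0$ is allowed:
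\begin{enumerate}
\item[(I)] a hyperplane $e^\perp\subset\R^{n+1}$, with normals $\pm e$;
\item[(II)] the wall of $\HH$, with normals $\pm N$;
\item[(III)] the half-hyperplanes $\nu_\pm^\perp\cap\HH$, with normals $\nu_\pm=\cos\theta\,N\pm\sin\theta\,e$, where $e\perp N$.
\end{enumerate}

\begin{lemma}\label{lem:sheet}
If a blow-up sequence has flat limit, then $0$ is a sheeting point. The box and the gradient bound depend only on the model.
\end{lemma}

\begin{proof}
Choose frames converging to a constant frame adapted to the model. Let $G=G_1$ in cases (I) and (II), and $G=G_2$ in case (III). By Proposition \ref{prop:tilt}, $G\to0$ uniformly on $\Si_i\cap B_{1/2}$.

Near a point outside the model, the area of $\Si_i$ tends to zero. There the proposition makes both $G_1$ and $G_2$ small, so $\Si_i$ is eventually empty near that point. In case (II), $\Si_i$ has no boundary in $B_{1/2}$, since $G_1=\sin\theta_i$ on $\pr\Si_i$. Now apply Lemma \ref{lem:graph} in a box of the corresponding type whose middle quarter contains the model.
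\end{proof}

\begin{theorem}\label{thm:compact}
For an admissible sequence in $U\subset M$,
\[\dim_\mH(S_\infty\cap\iM)\le n-7,\qquad \dim_\mH(S_\infty\cap\pM)\le n-n_*,\qquad\mu(S_\infty)=0.\]
\end{theorem}

\begin{proof}
We prove the following statement by induction on $k\le n$, for $k<7$ in $\R^{n+1}$ and for $k<n_*(\theta)$ in $\HH$.
\begin{itemize}
\item[$(*_k)$] Suppose the limit $\mu$ of a blow-up sequence is a cone invariant under an $(n-k)$-dimensional subspace $Y$, contained in the wall if there is one. Then $V$ is flat.
\end{itemize}

\step{1} Assume $(*_k)$. Suppose that, for some admissible sequence, $\mu$ has at $x$ a tangent measure $\mu'$ with this invariance, obtained along radii $r_j\to0$. We claim that $x$ is a sheeting point.

Use a chart centered at $x$ with $g(x)=\de$. If $i_j\to\infty$ fast enough, the sets $E_{i_j}/r_j$ form a blow-up sequence with limit measure $\mu'$. Any limit $V$ of it is flat, and the model can be chosen in terms of $\mu'$ alone. Let $\mathbf B$ be the box given by Lemma \ref{lem:sheet}. If $x$ were not a sheeting point, we could choose $i_j$ so that $\overline{\Si_{i_j}}$ is not a stack in $r_j\mathbf B$ with the gradient bound of that lemma. This is a contradiction.

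By stratification, the statements $(*_k)$ therefore imply the dimension bounds. The area bound then gives $\mu(S_\infty)=0$.

\step{2} If $k=0$, then $\mu$ is supported in the hyperplane $Y=e^\perp$. Testing the first variation with $\phi(x)\ip{x,e}e$ gives $\int\phi\,(1-\ip{\nu,e}^2)\,dV=0$. So $V$ is flat.

Now let $k\ge1$. Tangent measures at $z\notin Y$ are invariant under $Y+\R z$. By $(*_{k-1})$ and Step 1, all such $z$ are sheeting points. Also $\mu(Y)=0$. So $V$ is given by a $0$-stable minimal almost properly embedded capillary hypersurface $\Si$ of the complement of $Y$.

By the maximum principle, sheets of $\Si$ that touch at an interior point coincide, and a sheet tangent to the wall lies in it. Hence each component either lies in the wall, or has embedded interior away from the wall. In the latter case it is a product $C\times Y$, where $C$ is a $k$-dimensional $0$-stable cone with smooth compact connected link.

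\step{3} Let $k\ge2$. If $k=2$, the link is a geodesic. If $k\ge3$, it is totally geodesic by Simons' theorem \cite{Simons} or by the definition of $n_*(\theta)$. So, up to the set $Y$, each component is a hyperplane, the wall, or a half-hyperplane with normal $\cos\theta\,N+\sin\theta\,e$ for some $e\perp N$.

Sheets of a stack do not cross. This excludes two distinct hyperplanes, and also two half-hyperplanes with $e'\ne\pm e$. The wall and a half-hyperplane cannot both occur, since they do not form a stack at a point of the edge outside $Y$. Thus $V$ is flat. Note that for $k\ge2$ we have used the sequence only outside $Y$.

\step{4} Let $k=1$. We slice as in \cite{SS}. Write $\R^{n+1}=\R^2\times Y$. The components of $\Si$ are half-hyperplanes with edge $Y$, so $A_i\to0$ away from $Y$. By Proposition \ref{prop:tilt}(1) and the area bound, the integral of $|A_i|$ over the $\rho$-neighborhood of $Y$ in $B_2$ is at most $C\rho^{1/2}$. Hence $\int_{\Si_i\cap B_2}|A_i|\to0$.

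By the coarea formula and Sard's theorem we can choose $y_i\in Y\cap B_1$ with the following properties. The slice of $\overline{\Si_i}$ by the closed unit disc of $\R^2\times\{y_i\}$ misses $S_i$ and is a compact embedded curve. The oscillation of $\nu_i$ along each of its components tends to zero.

Let $\Pi$ be a component of $\Si$, with normal $\nu_\Pi$, which meets the unit circle at $\xi$. The slice contains an arc starting near $\xi$ along which $\nu_i\to\nu_\Pi$. The arc is therefore $C^1$-close to a segment issuing from $\xi$ in the direction $-\xi$. It either reaches the circle near $-\xi$ or ends on $\pr\Si_i$. In the second case $\ip{\nu_\Pi,N}=\cos\theta$.

In $\R^{n+1}$, arcs close to two different diameters would intersect, so $V$ is of type (I). In $\HH$, if $\xi$ is not in the wall, the arc must end on $\pr\Si_i$, so $\nu_\Pi=\nu_\pm$. If $\xi$ is in the wall, then $\nu_\Pi=\pm N$, so the arc runs across the half-disc without meeting the wall. Arcs of these two kinds would intersect. Hence $V$ is of type (II) or (III).
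\end{proof}

\subsection{Removable singularities}
\begin{theorem}\label{thm:remove}
Let $E_i\to E$ be admissible in $U\setminus\{p\}$, with $m_{E_i}\wto m$ on $U$ and $m(\{p\})=0$. Assume that $p\in\iM$ and $n<7$, or that $p\in\pM$ and $n<n_*$. Then $(m,E)$ is represented by a stack in a box containing $p$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:compact} we may shrink $U$ so that $S_\infty=\emptyset$. The limit $\Si$ is then smooth and $K$-stable in $U\setminus\{p\}$.

The measure $\mu$ on $U\setminus\{p\}$ is finite near $p$. By a cutoff argument, the first variation bound therefore extends to vector fields that vanish at $p$. These are the only fields used in the monotonicity formula centered at $p$. Hence $\mu(B_r(p))\le Cr^n$, the first variation bound extends across $p$, and tangent measures at $p$ are cones.

Choose radii $r_j\to0$ along which the lifted area measures of $\Si/r_j$ converge. Away from the origin, their limit is also the limit of $\Si_{i_j}/r_j$ for suitable $i_j$. By the last remark in Step 3 above, with $k=n$ and $Y=\{0\}$, this limit is flat.

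Apply Proposition \ref{prop:tilt} to $\Si/r_j$ with $S=\{0\}$, as in Lemma \ref{lem:sheet}. For a fixed large $j$ we obtain a box centered at $p$ in which $\Si$ lies in the middle third, is uniformly transverse to the axis, and has no boundary if the type is (II).

By smooth convergence, the same holds for $\Si_i$ over any compact subset of the punctured base, for large $i$. The covering argument of Lemma \ref{lem:graph} shows that $\Si_i$ is a stack over any fixed compact annulus in the base. Letting $i\to\infty$ and exhausting the punctured base, we find that $\Si$ is a stack over it, with bounded gradients. The puncture is removable as in Lemma \ref{lem:graph}. Since $m(\{p\})=0$, the extended stack represents $(m,E)$.
\end{proof}

\subsection{Main theorem}
A \emph{$\de$-chain} is a finite sequence of sets with $|E_j\sd E_{j+1}|\le\de$. Let $W_\de$ be the infimum of $\max_j\A(E_j)$ over all $\de$-chains from $\emptyset$ to $M$. The \emph{width} is $W=\sup_{\de>0}W_\de$.

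\begin{theorem}[Min-max theorem]\label{thm:minmax}
Under the assumptions of Theorem \ref{thm:main}, there are sets $\Om_i\to\Om$ with $\A(\Om_i)\to W$ and $m_{\Om_i}\wto m\neq0$, and a closed set $S$ satisfying the dimension bounds of that theorem, such that:
\begin{enumerate}
\item $m(S)=0$, and $(m,\Om)$ is represented on $M\setminus S$ by an almost properly embedded capillary hypersurface $\Si$;
\item a component of $\Si$ has multiplicity one if $h$ does not vanish identically on it, or if it has a boundary point at which $\theta\ne\frac\pi2$;
\item if $h$ has no zeros, distinct sheets meet only in a set of $\mH^n$-measure zero.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} is an immediate consequence. The proof is given in Section \ref{S:reg}.

\subsection{Nontriviality of the width}
\begin{lemma}\label{lem:width}
$\max\{\A(\emptyset),\A(M)\}<W<\infty$.
\end{lemma}

\begin{proof}
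The sublevel sets of a Morse function vary continuously and have bounded perimeter, so $W<\infty$. By \eqref{eq:m} and the relative isoperimetric inequality,
\[\A(E)-\A(\emptyset)\ge c|E|^{\frac n{n+1}}-C|E|\qquad\text{if }|E|\le|M|/2 .\]
Fix $v>0$ small. If $\de\le v$, every $\de$-chain from $\emptyset$ to $M$ has a member with $v\le|E|\le2v$. Hence $W>\A(\emptyset)$. The same argument applied to $M\setminus E$ gives $W>\A(M)$.
\end{proof}

\section{Almost minimizing sets}\label{S:am}

The following is Pitts' notion \cite{Pitts}, in the form used in \cite{LZZ}.

\begin{definition}
An \emph{$(\ep,\de)$-descent} of $\Om$ in a relatively open set $U$ is a $\de$-chain $\Om=E_0,\dots,E_l$ such that
\[E_j\sd\Om\subset U,\qquad\A(E_j)\le\A(\Om)+\de,\qquad\A(E_l)<\A(\Om)-\ep.\]
If there is none, $\Om$ is \emph{$(\ep,\de)$-almost minimizing} in $U$.
\end{definition}

\begin{proposition}\label{prop:pen}
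Let $\Om_i$ be $(\ep_i,\de_i)$-almost minimizing in $U_i$, with $\ep_i,\de_i\to0$, $\Om_i\to\Om$ and $m_{\Om_i}\wto m$. Suppose every compact subset of $U$ lies in $U_i$ for large $i$. Then there is a sequence $E_i$, admissible in $U$ with limiting data $(g,h,\theta)$, such that $E_i\to\Om$ and $m_{E_i}\wto m$.
\end{proposition}

\begin{proof}
Choose smooth functions $\psi_k$, $k\ge1$, with dense span in $C(M)$ and $\|\psi_k\|_{C^k}\le2^{-k}$. Put
\[
d(E,F)=\sum_k\Big[\big((m_E-m_F)(\psi_k)\big)^2+\Big(\int_M(\chi_E-\chi_F)\psi_k\Big)^2\Big].
\]
Fix $i$ large and set $\lambda=\sqrt{\ep_i}$ and $\mathcal G(F)=\A(F)+\lambda\,d(F,\Om_i)$. Constants below are independent of $i$.

\step{1} \emph{Minimization.} Let $\mathcal K$ be the set of endpoints of $\de_i$-chains that start at $\Om_i$, change it only in $U_i$, and have energy at most $\A(\Om_i)+\de_i$. By (P1), $\mathcal K$ is compact. By hypothesis, $\A\ge\A(\Om_i)-\ep_i$ on $\mathcal K$.

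Suppose $F_j\to F$ in $\mathcal K$ and $m_{F_j}\wto m'$. Then $m'\ge m_F$, and
\[\lim\mathcal G(F_j)\ge\mathcal G(F)+(1-C\lambda)(m'-m_F)(M)\ge\mathcal G(F).\]
So $\mathcal G$ has a minimizer $E=E_i$ on $\mathcal K$. From $\mathcal G(E)\le\A(\Om_i)$ we get $d(E,\Om_i)\le\sqrt{\ep_i}$. Hence $E_i\to\Om$ and $m_{E_i}\wto m$.

Let $\mathcal N=\{F:F\sd E\subset U_i,\ |F\sd E|\le\de_i\}$. Then $E$ also minimizes $\mathcal G$ on $\mathcal N$. Indeed, if $F\in\mathcal N$ had $\mathcal G(F)<\mathcal G(E)$, then $\A(F)<\A(\Om_i)$, so $F\in\mathcal K$, a contradiction.

\step{2} \emph{Linearization.} Expanding the squares gives
\begin{equation}\label{eq:lin}
0\le\mathcal G(F)-\mathcal G(E)=\A'(F)-\A'(E)+\lambda\,d(F,E)\qquad(F\in\mathcal N).
\end{equation}
Here $\A'(F)=m_F(a)-\int_Ff'$, with
\[
a=1+2\lambda\sum_k(m_E-m_{\Om_i})(\psi_k)\,\psi_k,\qquad f'=f-2\lambda\sum_k\Big(\int_M(\chi_E-\chi_{\Om_i})\psi_k\Big)\psi_k .
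\]
These functions are smooth, and $a\to1$, $f'\to f$ smoothly as $i\to\infty$. By the divergence theorem, $\A'$ is the energy \eqref{eq:A} for the data
\[g_i=a^{2/n}g,\qquad h_i=a^{-\frac{n+1}n}\big(f'+\Div(aZ)\big),\qquad\theta_i=\theta.\]

\step{3} \emph{Almost minimality.} We claim that
\begin{equation}\label{eq:Lmin}
\A'(E)\le\A'(F)+|E\sd F|\qquad(F\in\mathcal N).
\end{equation}
Let $F$ minimize the right side over $\mathcal N$; it exists by (P1). Put $x=\A'(E)-\A'(F)$. Then $|E\sd F|\le x\le C$, and we must show that $x=0$.

Let $\psi\ge0$ be smooth, $O=\{\psi>t\}$ and $F'=(E\cap O)\cup(F\setminus O)$. Since $F'\sd E\subset F\sd E$, the choice of $F$ gives $\A'(F)\le\A'(F')$. By (P3), for almost every $t$,
\[
\int_Oa\,d(m_F-m_E)\le C|E\sd F|+C\mH^n\big(\{\psi=t\}\cap(E\sd F)\big).
\]
Integrating over $0<t<\max\psi$ and using the coarea formula gives $(m_F-m_E)(a\psi)\le C\|\psi\|_{C^1}x$. Also $|(m_F-m_E)(a)|\le Cx$ by the definition of $x$. For a general smooth $\psi$, apply the first inequality to $\|\psi\|_\infty\pm\psi$. We obtain
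\[|(m_F-m_E)(a\psi)|\le C\|\psi\|_{C^1}x .\]
Taking $\psi=\psi_k/a$ shows that $d(F,E)\le Cx^2$. Now \eqref{eq:lin} gives $x\le C\lambda x^2$. As $x\le C$ and $\lambda$ is small, $x=0$. This proves \eqref{eq:Lmin}.

\step{4} \emph{The equation and stability.} By \eqref{eq:Lmin}, Theorem \ref{thm:DM} applies to $E$ in $U_i$. Let $E^t$ be the image of $E$ under the flow of a vector field $X$ tangent to the wall and compactly supported in $U_i$. Then $d(E^t,E)=O(t^2)$, so \eqref{eq:lin} shows that $E$ is stationary for $\A'$. By elliptic regularity, the regular part $\Si_i$ of its boundary is smooth and solves \eqref{eq:EL} for the data $(g_i,h_i,\theta)$.

Since $\Si_i$ is embedded and transverse to the wall, every $\phi\in C_c^\infty(\Si_i)$ is the normal speed of such an $X$, supported away from the singular set. Computing in the metric $g$,
\[
\frac d{dt}\Big|_{t=0}m_{E^t}(\psi)=\int_{\Si_i}\big(\psi H+\pr_\nu\psi-\Div(\psi Z)\big)\ip{X,\nu}.
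\]
There is no boundary term, because $\ip{\nu,N}=\sigma$. The mean curvature and the area are uniformly bounded. Hence
\[d(E^t,E)\le Ct^2\int_{\Si_i}\phi^2+o(t^2).\]
By \eqref{eq:lin}, the second variation of $\A'$ is at least $-C\lambda\int\phi^2$. So $\Si_i$ is $K$-stable with $K$ independent of $i$.
\end{proof}

\section{Existence of almost minimizing sets}\label{S:exist}

By a \emph{pair} we mean two sets $B_r(p)$ and $M\setminus\overline{B_{4r}(p)}$, with $p\in M$ and $r>0$. The two members of a pair have disjoint closures. Given two pairs, some member of the first and some member of the second also have disjoint closures. Indeed, if $r\le r'$, then $\overline{B_r(p)}$ either misses $\overline{B_{r'}(p')}$ or lies in $\overline{B_{3r'}(p')}$.

The next proof is a form of the Almgren--Pitts combinatorial argument; compare \cite{CD}.

\begin{proposition}\label{prop:exist}
There are $\ep_i,\de_i\to0$ and sets $\Om_i$ with $\A(\Om_i)\to W$ such that each $\Om_i$ is $(\ep_i,\de_i)$-almost minimizing in at least one member of every pair.
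\end{proposition}

\begin{proof}
By Lemma \ref{lem:width}, $\A(\emptyset),\A(M)<W-2\ep$ for small $\ep>0$. Choose $\de_0$ with $W_{\de_0}>W-\ep$. Call two sets \emph{linked} if they are joined by a $\de_0$-chain on which $\A\le W-\ep$. Then $\emptyset$ and $M$ are not linked.

Take $\de$ much smaller than $\ep$ and $\de_0$. By Lemma \ref{lem:interp} there is a chain $\emptyset=E_0,\dots,E_J=M$ with
\[\A(E_j)\le W+2\de,\qquad P(T_j)+|T_j|\le\de,\qquad T_j:=E_j\sd E_{j+1}.\]
Call $j$ \emph{low} if $\A(E_j)<W-2\ep$, and \emph{high} otherwise. It suffices to find a high $j$ such that $E_j$ is $(2\ep,\de)$-almost minimizing in a member of every pair. Suppose there is none. For each high $j$, fix a pair and a $(2\ep,\de)$-descent of $E_j$ in each of its members.

We make one observation. Let $(F_a)_{a\le l}$ and $(F'_b)_{b\le l'}$ be $(2\ep-C\de,C\de)$-descents of $E_j$ in sets with disjoint closures. Then their endpoints are linked. Indeed, the sets $F_{a,b}=F_a\sd F'_b\sd E_j$ satisfy
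\[\A(F_{a,b})=\A(F_a)+\A(F'_b)-\A(E_j).\]
This is at most $W-\ep$ if $a=l$ or $b=l'$. So we may pass from $F_{l,0}$ to $F_{l,l'}$ and then to $F_{0,l'}$.

Assign to a low $j$ the linking class of $E_j$. Assign to a high $j$ the class of the endpoints of its two descents, which is well defined by the observation. We show that $j$ and $j+1$ always receive the same class.

If both are low, this is clear. If exactly one is low, then by (P2) the other set has energy at most $W-2\ep+C\de$. Its descents then stay below $W-\ep$, and the claim follows.

If both are high, choose a descent $(F_a)$ of $E_j$ and a descent $(F'_b)$ of $E_{j+1}$ in sets with disjoint closures. By (P2), $(F'_b\sd T_j)$ is a $(2\ep-C\de,C\de)$-descent of $E_j$ in the same set as $(F'_b)$. Its endpoint is linked to that of $(F'_b)$, since they differ by $T_j$. It is linked to the endpoint of $(F_a)$ by the observation.

Thus $0$ and $J$ receive the same class, so $\emptyset$ and $M$ are linked. This is a contradiction.
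\end{proof}

\section{Regularity of the min-max limit}\label{S:reg}

\begin{proof}[Proof of Theorem \ref{thm:minmax}]
Take $\Om_i$ from Proposition \ref{prop:exist}. Passing to a subsequence, $\Om_i\to\Om$ and $m_{\Om_i}\wto m$. If $m=0$, then $\Om$ is $\emptyset$ or $M$ and $W=\A(\Om)$, contrary to Lemma \ref{lem:width}. So $m\neq0$.

Let $S$ be the closed set of points that lie in no box in which $(m,\Om)$ is represented by a stack. By Lemma \ref{lem:patch}, $(m,\Om)$ is represented on $M\setminus S$ by an almost properly embedded capillary hypersurface $\Si$. We must bound $S$.

Let $s_i$ be the supremum of those $s\le1$ such that $\Om_i$ is $(\ep_i,\de_i)$-almost minimizing in every ball of radius $s$. Changing $\Om_i$ inside a ball $B$ lowers the energy by at most $m_{\Om_i}(\overline B)+C|B|$. Since $m_{\Om_i}$ has no atoms, $s_i>0$.

\step{1} Suppose that $s_i>s>0$ along a subsequence. Cover $M$ by finitely many balls of radius $s$. In each of them, Proposition \ref{prop:pen} gives an admissible sequence with limit $(m,\Om)$. At each sheeting point, smooth convergence shows that $(m,\Om)$ is represented by a stack. Since $m\le2\mu$, Theorem \ref{thm:compact} gives the dimension bounds for $S$ and $m(S)=0$.

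\step{2} Suppose instead that $s_i\to0$. Choose $p_i$ such that $\Om_i$ is not almost minimizing in $B_{2s_i}(p_i)$, and assume $p_i\to p$. Then $\Om_i$ is almost minimizing in
\[U_i=M\setminus\overline{B_{8s_i}(p_i)},\]
and also in every ball of radius $s_i/2$. We claim that $m(\{p\})=0$.

Use a chart centered at $p$ with $g(p)=\de$, and write $x=(x_0,x')$. Consider vector fields $X_i$ in the chart with no $\pr_0$ component and with bounded $C^1$ norm. Suppose each $X_i$ is compactly supported in a set where $\Om_i$ is almost minimizing. Deform $\Om_i$ by the maps $x\mapsto x+tX_i(x)$. By the area formula, the energy has uniformly bounded second derivative for $|t|\le c$. If its first derivative at $t=0$ stayed away from zero, the energy would decrease monotonically by a fixed amount in one direction, giving a descent. Hence $\de\A_{\Om_i}(X_i)\to0$.

Fix $R$ small and let $X_i=\phi(|x|/R)\,(0,x'-p_i')$, where $\phi=1$ on $[0,\frac12]$ and $\phi=0$ on $[1,\infty)$. On $B_{11s_i}(p_i)$ we have $|X_i|\le Cs_i$. A partition of unity at scale $s_i$ therefore splits $X_i$ into a bounded number of fields with bounded $C^1$ norm, each supported in $U_i$ or in a ball of radius $s_i/2$. So again $\de\A_{\Om_i}(X_i)\to0$.

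The divergence of $X_i$ along any hyperplane is at least $n-1-CR\ge\frac12$ where $|x|\le R/2$. For large $i$ it is bounded everywhere by a constant independent of $R$. The wetting and potential terms contribute $O(R^n)$ to the first variation. Letting $i\to\infty$ gives
\[m(\{p\})\le C\,m(\{R/2\le|x|\le R\})+CR^n .\]
The claim follows as $R\to0$.

Now Proposition \ref{prop:pen} gives an admissible sequence in $M\setminus\{p\}$ with limit $(m,\Om)$. By Theorem \ref{thm:compact}, $S\setminus\{p\}$ satisfies the dimension bounds and is $m$-null. If those bounds allow a singular point at $p$, we are done. Otherwise $p\notin S$ by Theorem \ref{thm:remove}. This proves (1).

\step{3} Suppose two sheets of a stack with the same orientation coincide. Since orientations alternate, a sheet with the opposite orientation lies between them and coincides with both. Then $h=-h$ along this sheet, and $\sigma=-\sigma$ along its boundary. This proves (2).

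Two sheets with opposite orientations have the same second derivatives at almost every point where they meet, and so $h=0$ at those points. This proves (3).
\end{proof}

\appendix

\section{An interpolation lemma}\label{S:interp}

\begin{lemma}\label{lem:interp}
For every $\de>0$ there is $\de'>0$ with the following property. If $|E\sd F|\le\de'$, then there is a finite sequence $E=E_0,\dots,E_l=F$ with
\[\A(E_j)\le\max\{\A(E),\A(F)\}+\de,\qquad P(E_j\sd E_{j+1})+|E_j\sd E_{j+1}|\le\de .\]
\end{lemma}

\begin{proof}
Fix $\rho$ small and cover $M$ by finitely many balls $B_{\rho/2}(p_a)$. By the coarea formula, choose radii $t_a\in(\rho/2,\rho)$ such that the spheres $\pr B_{t_a}(p_a)$ are null for $m_E$ and $m_F$ and meet $E\sd F$ in area at most $2\de'/\rho$. The cells
\[D_a=B_{t_a}(p_a)\setminus\bigcup_{b<a}B_{t_b}(p_b)\]
partition $M$. Replace $E$ by $F$ one cell at a time, starting with the cells where $m_F(D_a)\le m_E(D_a)$. As in (P3), each intermediate set has energy at most $\max\{\A(E),\A(F)\}+C(\rho)\de'$.

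Two consecutive sets $E',F'$ in this sequence agree outside a ball $B_\rho(p)$. Join them through the sets $E'\setminus B_t(p)$ with $t$ increasing from $0$ to $\rho$, followed by the sets $F'\setminus B_t(p)$ with $t$ decreasing to $0$. This raises the energy by at most $C\rho^n$.

Choose finitely many values of $t$ so that $E'$ and $F'$ have perimeter at most $\rho^n$ in each open annulus between consecutive values. Then each step changes the set by a piece whose perimeter and volume are at most $C\rho^n$. Now choose first $\rho$ and then $\de'$ small.
\end{proof}

\section{Stable cones with small contact angle}\label{S:cones}

A function $v\ge0$ on an open subset of $\R^k$ is a \emph{classical solution} of the one-phase problem if $\{v>0\}$ is locally one side of a smooth hypersurface, $\Delta v=0$ in $\{v>0\}$, and $|Dv|=1$ on $\pr\{v>0\}$. It is \emph{stable} if
\[\int_{\{v>0\}}|D\phi|^2\ge\int_{\pr\{v>0\}}H_v\phi^2,\qquad H_v:=-D^2v(Dv,Dv),\]
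for all compactly supported smooth $\phi$. We use the following two results.

\begin{theorem}\label{thm:onephase}
Let $3\le k\le6$. Then $D^2v=0$ in $\{v>0\}$ in each of these cases:
\begin{enumerate}
\item $v$ is a one-homogeneous stable solution, classical in $\R^k\setminus\{0\}$ \textup{(\cite{OAI}; see \cite[Theorem 3 and Remark 4]{FR} for the stable case)};
\item $v$ is a classical stable solution in $\R^k$ \textup{(\cite[Corollary 1.2]{LoZ})}.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
Let $C$ be a stable capillary cone of dimension $3\le k\le6$, with link $\Gamma$. Reversing $\nu$ exchanges the angles $\theta$ and $\pi-\theta$. So we may assume that $s:=\ip{\nu,\pr_0}$ equals $\cos\theta$ on $\pr\Gamma$, with $\theta$ small.

\step{1} \emph{The cone is a graph.} Put $\beta=\frac{(k-2)^2}{4(k-1)}\le\frac45$ and assume $\cos\theta>\beta$. For $k=4$, the threshold $\beta=\frac13$ already appears in \cite{WZ}.

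The height $x_0$ is positive inside $\Gamma$, vanishes on $\pr\Gamma$, and satisfies $\Delta x_0=-(k-1)x_0$. So the first Dirichlet eigenvalue of $\Gamma$ is $k-1$. For $F$ vanishing on $\pr\Gamma$, stability and separation of variables give
\[
\int_\Gamma|A|^2F^2\le\int_\Gamma|\nabla F|^2+\frac{(k-2)^2}4\int_\Gamma F^2\le(1+\beta)\int_\Gamma|\nabla F|^2 .
\]
Take $F=(\cos\theta-s)_+$. Since $\Delta s=-|A|^2s$, we have $\int|\nabla F|^2=-\int|A|^2sF$. Hence
\[\int_\Gamma|A|^2F\,(\cos\theta+\beta s)\le0.\]
This forces $|A|^2F=0$, so $\nabla F=0$ and $F=0$. Thus $s\ge\cos\theta$ on $\Gamma$.

The interior of $C$ separates the open half-space, so its crossings with a vertical line alternate in orientation. As $s>0$, there is at most one crossing. Hence $C$ is the graph of $\tau v$ over $\{v>0\}$, where $\tau=\tan\theta$ and $v$ is one-homogeneous. The function $v$ satisfies
\begin{equation}\label{eq:v}
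\Delta v=\frac{\tau^2D^2v(Dv,Dv)}{1+\tau^2|Dv|^2},\quad|Dv|\le1\quad\text{in }\{v>0\},\qquad|Dv|=1\quad\text{on }\pr\{v>0\}.
\end{equation}
The boundary coefficient in \eqref{eq:stab} is $q=H_v\cos^3\theta$. Let $\Lambda$ be the maximum of $|D^2v|$ on the unit sphere, using one-sided values at the boundary.

\step{2} \emph{If $\Lambda$ is below a dimensional constant, then $C$ is flat.} On $\Gamma$ we have $|A|\le2\tau\Lambda$. By \cite[Lemma C.1]{LZZ},
\[\big|\pr_\eta|A|^2\big|\le C\cot\theta\,|A|^3\le C\Lambda|A|^2\qquad\text{on }\pr\Gamma.\]
Integrating Simons' identity gives
\[
\int_\Gamma|\nabla A|^2+(k-1-4\tau^2\Lambda^2)|A|^2\le C\Lambda\int_{\pr\Gamma}|A|^2 .
\]
We have $x_0^2+|\nabla x_0|^2=1-s^2\le\sin^2\theta$ on $\Gamma$, and $\pr_\eta x_0=-\sin\theta$ on $\pr\Gamma$. The divergence theorem for $|A|^2\nabla x_0/\sin\theta$ therefore gives
\[\int_{\pr\Gamma}|A|^2\le C\int_\Gamma(|A|^2+|\nabla A|^2),\]
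with $C$ independent of $\theta$. So $A=0$ if $\Lambda$ is small.

\step{3} Suppose there are non-flat cones with $\theta_j\to0$. Extend the functions $v_j$ by zero, and let $\Lambda_j$ be attained at $z_j$. By Step 2, $\Lambda_j$ is bounded below.

If $\Lambda_j$ is bounded, keep $v_j$ and work in $\R^k\setminus\{0\}$. If $\Lambda_j\to\infty$, replace $v_j$ by $\Lambda_jv_j(z_j+\cdot/\Lambda_j)$ and work in $\R^k$. In both cases \eqref{eq:v} and stability persist. The Hessians are locally uniformly bounded, and they are bounded below along a bounded sequence of points. By interior estimates for \eqref{eq:v}, these points stay at bounded distance from $\{v_j=0\}$. So a subsequence of $v_j$ converges locally uniformly to some $v$.

On the free boundary $|Dv_j|=1$. The Hessian bound then shows that each local piece of the free boundary has bounded curvature, and that $v_j$ increases along its normals for a definite distance. So each piece has a one-sided collar of definite size in $\{v_j>0\}$, which no other piece enters. In this collar the hodograph transform \cite{KN} turns \eqref{eq:v} into a uniformly elliptic problem with an oblique boundary condition. This bounds all derivatives. The convergence is therefore smooth in the interior and up to the boundary in each collar.

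In particular there is a component $\Om$ of $\{v>0\}$ on which $D^2v\not\equiv0$. There $v$ is harmonic, and $|Dv|^2\le1$ is subharmonic and nonconstant, with value $1$ on $\pr\Om$. By the Hopf lemma, $H_v>0$ on every piece of $\pr\Om$.

Now $H_v$ is the mean curvature of such a piece with respect to the normal $Dv$. If two distinct pieces touched, their normals would be opposite, with the complement of $\Om$ pinched between them. The sum of their mean curvatures at that point would then be at most zero, which is impossible. Hence $v\chi_\Om$ is a classical solution.

It is stable, by passing to the limit in \eqref{eq:stab} with $q=H_{v_j}\cos^3\theta_j$. It is either entire, or one-homogeneous and classical away from the origin, which has zero capacity. This contradicts Theorem \ref{thm:onephase}.
\end{proof}

\end{document}
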